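\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
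\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\Log}{\mathscr{L}\!\mathit{og}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\be}{\begin{enumerate}[(a)]}
\newcommand{\ee}{\end{enumerate}}
\DeclareMathOperator{\VC}{VectCon}
\DeclareMathOperator{\PicCon}{PicCon}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Parabolically equivariant vector bundles with connection]{Parabolically equivariant vector bundles with connection on Drinfeld's symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
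Let $F$ be a finite extension of $\Q_p$, let $\Omega$ be Drinfeld's symmetric space for $GL_n(F)$, and let $H$ be a closed subgroup of $GL_n(F)$ containing a Borel subgroup of $SL_n(F)$. We classify all $H$-equivariant vector bundles with flat connection on $\Omega$, with no finiteness assumption and over any complete base field. They correspond to the Weil--Deligne representations of an explicit group built from division algebras over $F$ and from Galois groups of Laurent series fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $F$ be a finite extension of $\Q_p$, let $K$ be a complete valued extension of $F$, and let $n\geq 2$. Drinfeld's symmetric space $\Omega$ is the rigid $K$-analytic space of lines in $n$-space that lie in no $F$-rational hyperplane. It carries an action of $G:=GL_n(F)$. For a closed subgroup $H$ of $G$, we write $\VC^H(\Omega)$ for the category of $H$-equivariant vector bundles with flat connection on $\Omega$, and $\PicCon^H(\Omega)$ for the group of isomorphism classes of objects of rank one.

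Let $D_m$ be the central division algebra over $F$ of invariant $1/m$, and let $G^0$ be the group of $g\in G$ with $|\det g|=1$. The Drinfeld tower attaches an object of $\VC^{G^0}(\Omega)$ to each smooth representation of $\cO_{D_n}^\times$. Ardakov and Wadsley \cite[Theorem A]{AW} proved that
\[\PicCon^{G^0}(\Omega)_{\rm tors}\cong\Hom(\cO_{D_2}^\times,K^\times)_{\rm tors}\]
when $n=2$ and $K$ contains the unramified quadratic extension of $F$. Taylor \cite[Theorem B]{Tay1} extended this to all ranks and all $n$. For $K\supseteq\breve F$ he showed that the objects of $\VC^{G^0}(\Omega)$ which are \emph{finite}, in the sense of Nori, are exactly those that come from the Drinfeld tower.

Both theorems assume finiteness, and both assume equivariance under all of $G^0$. In this paper we remove the first assumption, and we weaken the second to equivariance under a Borel subgroup of $SL_n(F)$. Bundles of new kinds then occur. Some have infinite monodromy, and some come from coverings of $\Omega$ outside the Drinfeld tower.

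\subsection{The main result}\label{MainSec}
Let $B\subset G$ be the group of upper triangular matrices. Throughout the paper,
\[H \text{ is a closed subgroup of } G \text{ containing } B\cap SL_n(F).\]
A \emph{type} is a subset $S$ of $\{1,\dots,n\}$ containing $n$. Let $P_S$ be the parabolic subgroup of those $g\in G$ that descend along the projection $F^n\to F^m$ onto the last $m$ coordinates, for every $m\in S$. We write $g_m\in GL_m(F)$ for the induced element. There is a unique type $S$ with $P_S\cap SL_n(F)\subseteq H\subseteq P_S$. Put
\[S^+:=\{m : m\in S\text{ and }m+1\in S\}.\]

Let $k$ be an algebraic closure of the residue field $\F_q$ of $F$. The group $D_h^\times$ acts by quasi-isogenies on the one-dimensional formal $\cO_F$-module of height $h$ over $k$, and hence on the perfect field $k(\!(x^{1/p^\infty})\!)$. Lifting this action in all possible ways to an algebraic closure gives a locally profinite group $\wt D_h^\times$ and an exact sequence
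\[1\to I\to \wt D_h^\times\to D_h^\times\to 1,\]
where $I$ is the absolute Galois group of $k(\!(x)\!)$. The isomorphism $D_m\otimes D_{m+1}^{\rm op}\cong D_{m(m+1)}$ gives a homomorphism $j_m(d,d'):=d\otimes d'^{-1}$ from $D_m^\times\times D_{m+1}^\times$ to $D_{m(m+1)}^\times$. Define
\[\Gamma_H\subset H\times\prod_{m\in S}D_m^\times\times\prod_{m\in S^+}\wt D_{m(m+1)}^\times\]
to be the closed subgroup of tuples $(g,(d_m),(\gamma_m))$ such that
\[\Nrd d_m=\det g_m\quad(m\in S),\qquad \gamma_m\text{ lifts }j_m(d_m,d_{m+1})\quad(m\in S^+).\]
The projection $\Gamma_H\to H$ is surjective, and its kernel $\Delta_S$ is profinite. For $m\in S^+$ let $\chi_m$ be the character of $P_S$, and hence of $\Gamma_H$, given by
\[\chi_m(g):=q^{(m+1)v(\det g_m)-m\,v(\det g_{m+1})},\]
where $v$ is the normalised valuation of $F$.

A \emph{Weil--Deligne representation} of $\Gamma_H$ is a continuous finite-dimensional $K$-linear representation $\rho$ that is trivial on an open subgroup of $\Delta_S$, together with commuting endomorphisms $N_m$, for $m\in S^+$, such that
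\[\rho(\gamma)N_m\rho(\gamma)^{-1}=\chi_m(\gamma)N_m\qquad\text{for all }\gamma\in\Gamma_H.\]
The $N_m$ are automatically nilpotent. These representations form a tensor category $\WD(\Gamma_H)$.

\begin{MainThm}\label{ThmA}
Suppose that $K$ contains the maximal abelian extension $F^{\rm ab}$ of $F$. Then there is a rank-preserving equivalence of $K$-linear tensor categories
\[\VC^H(\Omega)\quad\stackrel{\simeq}{\longrightarrow}\quad\WD(\Gamma_H).\]
\end{MainThm}

The hypothesis on $K$ only simplifies the statement. Theorem \ref{AnyK} gives the classification over every complete extension of $F$, in terms of semilinear representations.

If $H\supseteq SL_n(F)$, then $\Gamma_H=\{(g,d)\in H\times D_n^\times:\det g=\Nrd d\}$ and there are no operators $N_m$. For $H=G^0$, the representations with finite image give the bundles classified by Taylor. If $n=2$ and $H=B$, then $\Delta_S$ is an extension of $SL_1(D_2)$ by the whole group $I$, and there is one monodromy operator. In general we obtain the following.

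\begin{MainCor}\label{CorB}
Suppose that $K$ is algebraically closed.
\be
\item The connection underlying any object of $\VC^H(\Omega)$ becomes unipotent on a finite \'etale covering of $\Omega$.
\item All of these connections become trivial on finite \'etale coverings if and only if $S^+=\emptyset$.
\item All of them become trivial on layers of the Drinfeld tower if and only if either $S=\{n\}$, or $n\geq3$ and $S=\{1,n\}$.
\ee
\end{MainCor}

Thus for $n\geq 3$, equivariance under the stabiliser of a hyperplane already forces a connection to come from the Drinfeld tower, while equivariance under the stabiliser of a line does not. In rank one we recover \cite[Theorem A]{AW}, without the restrictions on the order of the bundle, on $n$ or on $K$.

\begin{MainCor}\label{CorC}
For every complete extension $K$ of $F$,
\[\PicCon^{G^0}(\Omega)\cong\Z/(q^n-1)\Z\times\Hom(1+\pi\cO_F,K^\times).\]
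This group is isomorphic to $\Hom(\cO_{D_n}^\times,K^\times)$ when $K$ contains the unramified extension of $F$ of degree $n$.
\end{MainCor}

Neither the torus nor the unipotent radical can be dropped from the hypothesis on $H$. In homogeneous coordinates $[z_1:\cdots:z_n]$, the connection $d+c\,d\log(z_1/z_2)$ on $\cO$ is equivariant under the diagonal torus, and $d+d(z_{n-1}/z_n)$ is equivariant under the unipotent radical of $B$. For $c\notin\Q$ both have infinite order, so Corollary \ref{CorB}(a) fails for them. We do not treat compact open subgroups of $G$.

\subsection{Motivation and method}
The theorem comes from a description of the quotient of $\Omega$ by the unipotent radical $U$ of $B$. Up to the action of a compact group, $\Omega/U$ is a product of $n-1$ perfectoid punctured discs, and the diagonal torus supplies a Frobenius map on each factor. Flat connections can be transported through such a description, although it exists only in the category of diamonds. The $p$-adic local monodromy theorem then settles the case of $B$.

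When $B$ is enlarged to a minimal parabolic subgroup, either one punctured disc is replaced by $\bP^1$, or two are replaced by a punctured Banach--Colmez space of dimension two. We prove that on the latter every Frobenius-invariant connection is trivial. This determines which $B$-equivariant connections are equivariant under a larger group.

\subsection{An overview of related work}
The closest earlier results are those of \cite{AW} and \cite{Tay1} recalled above. The paper \cite{Tay2} treats finite equivariant bundles without a given connection. Taylor's proof uses the theorem of Scholze and Weinstein \cite[Theorem 7.3.1]{SW} on equivariant coverings of $\Omega$. We do not use that theorem, but the geometry of \S\ref{FlagSec} extends their description of the two towers by bundles on the Fargues--Fontaine curve. Parabolic quotients of the Lubin--Tate tower were described in such terms by Hansen in the appendix to \cite{JL}. See also \cite[\S II.3]{FS}, and \cite{BMR} for related moduli spaces of extensions.

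Ansch\"utz, Bosco, Le Bras, Rodr\'iguez Camargo and Scholze \cite{ABLRS} discovered that analytic $D$-modules depend only on the underlying diamond and satisfy strong descent properties. The case $S=\{n\}$ of Theorem \ref{ThmA} is a natural consequence of their point of view, so our main contribution is the case of a proper parabolic subgroup. We give a direct proof of the small part of their theory that we need, by approximating maps to smooth affinoids as in \cite{Vez}.

The main external input is Kedlaya's form \cite{KedFam} of the monodromy theorem of Andr\'e, Kedlaya and Mebkhout. Our Theorem \ref{Monodromy} is a variant of the several-variable theorem \cite[Theorem 3.3.6]{KedFam}, and Lemma \ref{Generize} adapts the generization argument of \cite[\S3.4]{KedSS}. Theorem \ref{Purity} is in the spirit of Fargues's theorem \cite{Far} that certain punctured Banach--Colmez spaces are simply connected. The formalism of \S\ref{PeriodSec} is modelled on Fontaine's admissible representations.

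\subsection{Conventions and notation}
We fix a uniformiser $\pi$ of $F$, and normalise the norm on $K$ by $|p|=1/p$. We write $D_m^1:=SL_1(D_m)$. Homomorphisms between topological groups are continuous. A \emph{connection} is a vector bundle of finite rank with a flat connection. We write
\begin{itemize}
\item $\VC(X)$ for the category of connections on $X$,
\item $H^0(X,\sV)$ for the space of \emph{horizontal} sections of $\sV$, and
\item $H^0(X,\varinjlim\sV_a):=\varinjlim H^0(X,\sV_a)$ for an ind-object.
\end{itemize}
An equivariant structure on $\sV$ is required to be continuous: the stabiliser of each affinoid subdomain $X$ must act continuously on $\sV(X)$. Continuity in the operator norm, as imposed in \cite{AW}, is equivalent to this by equation (\ref{lambda}) below. We use the language of diamonds \cite{ECD}, with the usual cut-off cardinal, and we do not distinguish a locally profinite set from the sheaf it defines.

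\section{Background from algebra}

\subsection{Parabolic subgroups}
For a type $S$ put
\[Q_S:=\{g\in P_S:\det g_m=1\text{ for all }m\in S\}.\]
For the type $S_0:=\{1,\dots,n\}$ we have $P_{S_0}=B$ and $Q_{S_0}=U$. By the Bruhat decomposition, $H\cap SL_n(F)=P_S\cap SL_n(F)$ for a unique $S$. Since $H$ normalises this group, $H\subseteq P_S$. For $1\leq m<n$, the group $H$ contains
\[t_m:={\rm diag}(1,\dots,1,\pi^{-m},\pi,\dots,\pi),\]
where $\pi$ occurs $m$ times. Note that $\det(t_m)_j$ is $\pi^j$ for $j\leq m$, and is $1$ for $j>m$.

\begin{lem}\label{Integrate}
Let $H$ act by $K$-algebra automorphisms on a finite-dimensional $K$-algebra $\fE$. Let $\lambda$ be a homomorphism from an open subgroup of $Q_S$ to $\fE^\times$. Suppose that for each $h\in H$ we have $h(\lambda(g))=\lambda(hgh^{-1})$ for all $g$ near $1$. Then there is a homomorphism $\Lambda\colon Q_S\to\fE^\times$ which agrees with $\lambda$ near $1$ and satisfies $h(\Lambda(g))=\Lambda(hgh^{-1})$ for all $h\in H$ and $g\in Q_S$.
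\end{lem}
\begin{proof}
Coordinates of the second kind show that $\lambda$ is locally $\Q_p$-analytic. Its derivative $d\lambda\colon\Lie Q_S\to\fE$ is $H$-equivariant. Some diagonal element of $H$ contracts $\Lie U$, and automorphisms of $\fE$ preserve eigenvalues. Hence $d\lambda(u)$ is nilpotent for every $u\in\Lie U$.

As an algebraic group over $\Q_p$, $Q_S$ is the semidirect product of a simply connected semisimple group and a unipotent subgroup of $U$. So $d\lambda$ is the derivative of a unique algebraic homomorphism $\Lambda$. Uniqueness gives the equivariance.
\end{proof}

\subsection{Laurent series fields}\label{LaurentSec}
Let $\bX_h$ be the Honda formal $\cO_F$-module of height $h$ over $\F_q$, with $[\pi](x)=x^{q^h}$. Its endomorphism ring over $k$ is $\cO_{D_h}$. So $D_h^\times$ acts continuously on $\bS:=\Spa k(\!(x^{1/p^\infty})\!)$, and
\begin{equation}\label{xtransform}
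d^*x=x^{q^{v(\Nrd d)}}u_d\qquad\text{with }u_d\in k^\times(1+\mathfrak m),
\end{equation}
where $\mathfrak m$ is the maximal ideal. Let $\wt\bS\to\bS$ be given by a completed algebraic closure. Then $\wt D_h^\times$ is the group of automorphisms of $\wt\bS$ lying over an element of $D_h^\times$.

By Krasner's lemma, the action of a small open subgroup of $\cO_{D_h}^\times$ extends continuously to any given finite extension of $k(\!(x)\!)$. Hence $\wt D_h^\times$ is locally profinite for the topology of pointwise convergence on the algebraic closure, and it acts continuously on $\wt\bS$.

\begin{lem}\label{Lang}
Let $\kappa\supseteq k$ be algebraically closed, let $q'>1$ be a power of $p$, and let $E$ be a finite extension of $\kappa(\!(x)\!)$. Suppose that the automorphism $\sigma\colon\sum a_ix^i\mapsto\sum a_i^{q'}x^i$ extends to $E$. Then $E=\kappa(\!(y)\!)$ for some $y$ with $x\in\F_{q'}[[y]]$.
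\end{lem}
\begin{proof}
The extension of $\sigma$ acts bijectively and semilinearly on each $\mathfrak m_E/\mathfrak m_E^i$. By Lang's theorem these spaces are spanned by their fixed vectors, and the transition maps are surjective on fixed vectors. So there is a $\sigma$-fixed uniformiser $y$. Since $x$ is also fixed, its expansion in $y$ has coefficients in $\F_{q'}$.
\end{proof}

The group $\Delta_S$ is an extension of $\prod_{m\in S}D_m^1$ by $\prod_{m\in S^+}I$. Forgetting components gives a surjection $\Delta_{S_0}\to\Delta_S$. For $1\leq m<n$ put
\[S_m:=S_0\setminus\{m\},\qquad\Delta^{(m)}:=\ker(\Delta_{S_0}\to\Delta_{S_m}).\]

\begin{lem}\label{Kernel}
The kernel of $\Delta_{S_0}\to\Delta_S$ is generated by the $\Delta^{(m)}$ with $m\notin S$.
\end{lem}
\begin{proof}
The group $\Delta^{(m)}$ surjects onto $D_m^1$, and its other components $d_j$ are trivial. So we may modify an element of the kernel until all its components $d_j$ are trivial. It then lies in the product of the copies of $I$ indexed by $j\notin S^+$. For such $j$, one of $j$ and $j+1$ is some $m\notin S$, and the $j$th copy of $I$ lies in $\Delta^{(m)}$.
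\end{proof}

\subsection{Some integer-valued polynomials}
\begin{lem}\label{Polys}
Fix $r\geq1$. For each $l\geq 1$ there is $e_l\in\Q[\theta]$ such that
\be
\item $e_l\equiv1\bmod\theta^r$,
\item $e_l\equiv0\bmod(\theta-j)^r$ for $j=\pm1,\dots,\pm l$, and
\item the derivatives of $e_l$ satisfy $|e_l^{(i)}(j)|_p\leq(2lr^2)^i$ for all $j\in\Z$ and $i\geq0$.
\ee
\end{lem}
\begin{proof}
Put $b_l:=(-1)^l\binom{\theta-1}{l}\binom{\theta+l}{l}$ and $e_l:=1-(1-b_l^r)^r$. Then (a) and (b) are clear, and $e_l$ is integer-valued of degree $2lr^2$. Now $d/d\theta=\sum_{a\geq1}(-1)^{a-1}\delta^a/a$, where $\delta$ is the forward difference operator. Since $|1/a|_p\leq a$, this gives (c).
\end{proof}

\section{Topics in rigid analytic geometry}

\subsection{Connections on smooth rigid spaces}\label{RigidSec}
Let $X$ be a smooth rigid $K$-analytic space. Then $\VC(X)$ is an abelian tensor category. If $X$ is connected, a horizontal section that vanishes at a point vanishes everywhere. So $H^0(X,\sV)$ is finite-dimensional, and restriction to a non-empty open subspace is injective.

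\begin{lem}\label{BaseChange}
Suppose that $X$ is an increasing union of geometrically connected affinoids $X_i$, and let $\sV\in\VC(X)$.
\be
\item $H^0(X,\sV)=H^0(X_i,\sV)$ for large $i$.
\item $H^0(X_{K'},\sV)=H^0(X,\sV)\otimes_KK'$ for every complete extension $K'$ of $K$.
\ee
\end{lem}
\begin{proof}
Part (a) holds because the spaces $H^0(X_i,\sV)$ decrease and are finite-dimensional. It reduces (b) to the affinoid case. Any element of $\sV(X)\widehat\otimes K'$ lies in $\sV(X)\widehat\otimes W$ for some closed subspace $W\subseteq K'$ of countable type. Expanding in a Schauder basis of $W$ shows that $\widehat\otimes K'$ commutes with the kernel of $\nabla$.
\end{proof}

In particular, triviality and unipotence can be tested after extending $K$.

Suppose that $X$ is affinoid, and fix a closed embedding of $X$ in a unit polydisc. Two maps to $X$ are \emph{congruent modulo $p^a$} if their coordinates are. By Cauchy's theorem, the Taylor series of a connection $\sV$ converges on a neighbourhood of the diagonal in $X\times X$. So for $a$ large, depending only on $\sV$, any two congruent maps $f,f'$ from a smooth affinoid to $X$ give a horizontal \emph{Taylor isomorphism} $f^*\sV\cong f'^*\sV$. These isomorphisms are transitive. For $a$ large they are compatible with any given morphism, tensor product or pull-back.

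\begin{lem}\label{Generize}
Let $K$ be algebraically closed. Let $A$ be an open annulus or open disc centred at $0$, with coordinate $x$, and let $X$ be a product of closed annuli and closed discs. Let $M\in\VC(A\times X)$. Suppose that the fibre $M_\xi$ of $M$ along $A$ is unipotent for every point $\xi$ in the Shilov boundary of $X$. Then
\[M\cong(\pr^*M_0,\ \pr^*\nabla+N\,dx/x)\]
for some $M_0\in\VC(X)$ and some nilpotent endomorphism $N$ of $M_0$. If each $M_\xi$ is trivial, then $N=0$.
\end{lem}
\begin{proof}
Identify $M$ with its global sections. Let $r$ be its rank, let $\theta=x\partial_x$, and put $M_0:=\ker\theta^r$. We can write $M_\xi=\cO\otimes W_\xi$, where $\theta$ acts on the vector space $W_\xi$ by a nilpotent operator $N_\xi$; for a disc, $N_\xi=0$. If $w\in M$ has image $\sum x^jw_j$ in $M_\xi$, with $w_j\in W_\xi$, then by Lemma \ref{Polys} the image of $e_l(\theta)w$ is
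\[w_0+\sum_{j>l\text{ or }j<-l}x^j\,e_l(j+N_\xi)\,w_j.\]
The operators $e_l(j+N_\xi)$ have norm $O(l^r)$, uniformly in $j$. On a closed annulus or disc $A'\subset A$ the terms $x^jw_j$ decay exponentially. So this expression tends to $w_0$.

The norm of a section over $A'\times X$ is the maximum of its norms over the finitely many $\xi$. Hence $e(w):=\lim_le_l(\theta)w$ exists, and it lies in $M_0$. Checking at each $\xi$ in the same way gives
\[w=\sum_{j\in\Z}x^j\,e(x^{-j}w)\quad\text{for an annulus},\qquad w=\sum_{j\geq0}x^j\,e(\partial_x^jw/j!)\quad\text{for a disc}.\]
Submodules of finite modules over affinoid algebras are closed, so $M_0$ generates $M$ over each $A'\times X$.

Choose generators $u_1,\dots,u_s\in M_0$ over one such $A'\times X$. Given $w\in M_0$, write $w=\sum f_iu_i$ there. Comparing constant terms at each $\xi$ gives $w=\sum f_{i,0}u_i$, where $f_{i,0}\in\cO(X)$ is the constant term of $f_i$. So $M_0$ is finite over $\cO(X)$. It is stable under the derivations of $X$, so it is a connection on $X$. The map $\pr^*M_0\to M$ is surjective, and it is injective because the expansions above are unique. Take $N:=\theta|_{M_0}$.
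\end{proof}

\subsection{Connections on diamonds}
Consider uniform Huber pairs $(R,R^+)$ over $(K,K^\circ)$. Such a pair is the colimit of a filtered system $(R_i,R_i^+)$ when $\varinjlim R_i^+/p^a=R^+/p^a$ for all $a$. We regard a smooth affinoid algebra $A$ as the pair $(A,A^\circ)$. A \emph{presentation} of $(R,R^+)$ is an expression of it as a filtered colimit of smooth affinoid algebras.

Every pair has a canonical presentation. It is indexed by the finite subsets $J\subset R^+$, together with a Weierstrass domain $X$ in the unit polydisc on $J$ through which $\Spa(R,R^+)$ factors. Indeed $\varinjlim\cO(X)^\circ\to R^+$ is surjective. If $b\in\cO(X)^\circ$ maps into $p^aR^+$, then $X(|b|\leq|p|^a)$ also occurs in the system, which gives injectivity modulo $p^a$.

\begin{lem}\label{Approx}
Let $(B_j)$ be a presentation of $(R,R^+)$, let $A$ be a smooth affinoid algebra, and let $f\colon(A,A^\circ)\to(R,R^+)$ be a morphism. For every $a$ there is a morphism $f'\colon A\to B_j$, for some $j$, which is congruent to $f$ modulo $p^a$.
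\end{lem}
\begin{proof}
Write $A=K\langle z\rangle/\mathfrak a$, with $\mathfrak a$ generated by a tuple $g$. By smoothness there is a matrix $M$ over $K\langle z\rangle$ such that $g+(\partial g/\partial z)Mg\equiv0\bmod\mathfrak a^2$. So $\Phi(z):=z+M(z)g(z)$ satisfies
\[|\Phi(b)-b|\leq c|g(b)|,\qquad|g(\Phi(b))|\leq c|g(b)|^2\]
for all power-bounded tuples $b$ with $g(b)$ small. The constant $c$ depends only on $g$ and $M$. Choose a tuple $b$ in some $B_j^\circ$ very close to $f(z)$. After increasing $j$, the tuple $g(b)$ is very small in $B_j$. The iterates $\Phi^i(b)$ then converge to a zero of $g$ near $b$.
\end{proof}

\begin{prop}\label{Extend}
The assignment $A\mapsto\VC(A)$ extends from smooth affinoid algebras to a pseudofunctor on uniform Huber pairs which commutes with filtered colimits.
\end{prop}
\begin{proof}
For a presentation $B_\bullet$ of $(R,R^+)$ put $\VC(B_\bullet):=\varinjlim\VC(B_j)$. Let $f\colon A\to R$ be as in Lemma \ref{Approx} and let $\sV\in\VC(A)$. Two approximations to $f$ modulo $p^a$ become congruent over some $B_j$. So for $a$ large the Taylor isomorphisms canonically identify all the objects $f'^*\sV$. This defines an exact tensor functor $f^*\colon\VC(A)\to\VC(B_\bullet)$, compatible with pull-back in $A$.

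A morphism between two presented pairs therefore induces a functor between the colimit categories. These functors are compatible with composition: if $f'$ approximates $f$ and $g'$ approximates $g$ well enough, then $g'f'$ approximates $gf$. Applying this to the identity map shows that $\VC(B_\bullet)$ is independent of the presentation. Finally, canonical presentations are functorial. So those of the terms of a filtered system assemble into a presentation of its colimit.
\end{proof}

An object of $\VC(B_j)$ that represents $\sV\in\VC(R,R^+)$ is called a \emph{model} of $\sV$. Extending scalars on models gives base change functors for complete extensions of $K$.

\begin{prop}\label{Descent}
$\VC$ is a stack for the pro-\'etale topology on affinoid perfectoid spaces over $K$.
\end{prop}
\begin{proof}
Let $T=\Spa(R,R^+)$ have presentation $(B_j)$. A standard rational covering of $T$ is defined over some $B_j$. So is a finite \'etale covering, by \cite[Proposition 5.4.53]{GR}. In either case the terms of the \v Cech nerve are the colimits of the corresponding terms over the $B_j$, by their universal properties. Connections on smooth affinoids satisfy descent for these coverings, and filtered colimits of categories commute with finite limits. So $\VC$ satisfies descent for them.

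Descent for all \'etale coverings follows by \cite[Proposition 8.2.20]{KL}. An affinoid pro-\'etale covering is a cofiltered limit of affinoid \'etale coverings, so another use of Proposition \ref{Extend} finishes the proof.
\end{proof}

For a pro-\'etale stack $X$ over $K$ we now define $\VC(X):=\varprojlim_{T\to X}\VC(T)$, where $T$ runs over affinoid perfectoid spaces. This satisfies descent along surjections of pro-\'etale stacks. In particular it satisfies descent along torsors under locally profinite groups \cite[Lemma 10.13]{ECD}.

\begin{prop}\label{Compare}
\be
\item For a smooth rigid space $X$, we have $\VC(X^\diamond)=\VC(X)$.
\item If $X'=\varprojlim X_i$ is a limit of finite \'etale coverings of a smooth affinoid $X$, then $\VC(X')=\varinjlim\VC(X_i)$.
\ee
\end{prop}
\begin{proof}
Working locally, assume that $X$ is affinoid and has a toric chart. Adjoining $\overline K$ and the $p$-power roots of the coordinates gives an affinoid perfectoid covering $X_\infty=\varprojlim X_{(j)}$, with each $X_{(j)}\to X$ finite Galois. By almost purity, the terms of the \v Cech nerve of $X'\times_XX_\infty\to X'$ are affinoid perfectoid. They are presented by the terms of the \v Cech nerves of $X_i\times_XX_{(j)}\to X_i$. Now (b) follows from Proposition \ref{Extend} and Galois descent, and (a) is the case $X'=X$.
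\end{proof}

\subsection{Equivariant connections}
Let a locally profinite group $\Gamma$ act continuously on a smooth rigid space $X$. An equivariant structure on $\sV\in\VC(X)$ is \emph{smooth} if, for each affinoid $X_0\subseteq X$, every $g$ near $1$ acts on $\sV(X_0)$ through the Taylor isomorphism between $g$ and the identity.

\begin{lem}\label{SmoothEq}
$\VC([X/\Gamma])$ is the category of smoothly equivariant connections on $X$.
\end{lem}
\begin{proof}
Let $\Gamma_0$ be a compact open subset of $\Gamma$. By Proposition \ref{Compare}(b), $\VC(X_0\times\Gamma_0)$ is the colimit of the categories attached to the finite quotients of $\Gamma_0$. The action map is approximated by maps that are locally constant in $g$. So a descent datum is a family of isomorphisms $g^*\sV\cong\sV$ which satisfies the cocycle condition and is locally constant with respect to the Taylor isomorphisms. Given the cocycle condition, this last property is smoothness.
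\end{proof}

Let $\sK$ be the connection on $\mathbb G_m$ with basis $1,\ell$ and $\nabla\ell=dz/z$. It is an extension of $\cO$ by $\cO$. If $X$ is a sheaf over $K$ and $f\in\cO^\flat(X)^\times$, let $\sK(f)$ be the pull-back of $\sK$ along $f^\sharp$. Call a unit $u$ \emph{negligible} if locally it is a root of unity times $1+\varepsilon$, with $\varepsilon$ topologically nilpotent.

\begin{lem}\label{Kummer}
Let $\Gamma$ act on $X$ over $K$, and let $a\colon\Gamma\to p^{\Z}$ be a locally constant character. Suppose that $u_\gamma:=\gamma^*f/f^{a(\gamma)}$ is a negligible unit on $X\times\Gamma$. Then $\sK(f)$ descends to $[X/\Gamma]$ by the rule
\[\gamma^*1=1,\qquad\gamma^*\ell=a(\gamma)\ell+\log u_\gamma^\sharp.\]
\end{lem}
\begin{proof}
On $\mathbb G_m^2$, the rule $\ell\mapsto\ell_1+\ell_2$ identifies $\sK(z_1z_2)$ with the Baer sum of $\sK(z_1)$ and $\sK(z_2)$. This identification is associative and commutative. On the union of the open unit discs around the roots of unity, $\ell-\log z$ splits $\sK$ compatibly with it. So $f\mapsto\sK(f)$ is an additive functor on the group of units modulo negligible units, and it is natural in $X$. It is $\Z[1/p]$-linear because extensions form a $K$-linear Picard category. The class of $f$ in this group satisfies $\gamma^*f=f^{a(\gamma)}$, which gives the descent datum.
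\end{proof}

We put $\Log(f):=\varinjlim_a\Sym^a\sK(f)$. This is a polynomial algebra in $\ell$, with a horizontal derivation $\partial/\partial\ell$.

\subsection{Connections on perfectoid punctured polydiscs}\label{DiscSec}
In \S\ref{DiscSec} and \S\ref{PuritySec}, $K$ is algebraically closed.

Let $\bD$ be the inverse limit of the open unit disc under $x\mapsto x^p$. Then $\bD^*:=\bD\setminus\{0\}$ is $\Spd K\times_k\bS$. We put $\wt\bD^*:=\Spd K\times_k\wt\bS$. A closed annulus or disc in $\bD$ is affinoid perfectoid. It is presented by the classical annuli or discs with coordinates $x^{1/p^j}$, and we call $j$ the \emph{level}. A \emph{box} is a product of closed annuli.

A finite separable extension $k(\!(y)\!)$ of $k(\!(x)\!)$ gives a finite \'etale covering of $\bD^*$ by another copy of $\bD^*$, and $\wt\bD^*$ is the limit of these coverings. Here $x/y^e$ is negligible, where $e$ is the degree. So the covering sends Gauss points to Gauss points, and $\Log(x)$ pulls back to $\Log(y)$.

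Fix a power $q'>1$ of $p$, and let $\varphi$ be the $K$-linear map $x\mapsto x^{q'}$. We need the following result over arbitrary, not necessarily discretely valued, fields.

\begin{thm}[{\cite[Theorem 1.5.7]{KedFam}}]\label{Kedlaya}
Let $\kappa$ be the residue field of $K$, and let $M$ be a differential module over the Robba ring $\cR$ of $K$ with $\varphi^*M\cong M$. Then there is a finite separable extension $E$ of $\kappa(\!(x)\!)$ such that $M$ becomes unipotent over the corresponding finite \'etale extension $\cR_E$ of $\cR$.
\end{thm}

The theorem is stated there for solvable $M$. Solvability follows from the Frobenius structure by \cite[Theorem 17.2.1]{KedBook}.

\begin{prop}\label{OneVar}
Let $\sW\in\VC(\bD^*)$ satisfy $\varphi^*\sW\cong\sW$. Then there is a finite separable extension $k(\!(y)\!)$ of $k(\!(x)\!)$ such that the pull-back of $\sW$ to the corresponding covering is unipotent on every closed annulus.
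\end{prop}
\begin{proof}
Take a model $M_0$ of $\sW$ on an annulus $\rho^{q'}\leq|x|\leq\rho$. Choose its level so large that the given isomorphism between the two boundary circles is defined there. After pulling back by a power of $\varphi$, which changes $\rho$, we may assume that the level is $0$.

The pull-backs of $M_0$ under the powers of $\varphi$ glue to a connection $M$ on the classical annulus $\rho^{q'}\leq|x|<1$. It satisfies $\varphi^*M\cong M$ near the outer boundary. On any closed annulus in $\bD^*$, we have $\sW\cong(x^{1/q'^{\,l}})^*M$ for all large $l$.

Choose a Galois extension $E$ as in Theorem \ref{Kedlaya}. Its Galois group acts on the horizontal sections of $M\otimes\cR_E[\log x]$. Replace $E$ by the fixed field of the kernel of this action. It is then the smallest extension over which $M$ becomes unipotent. Since $\varphi^*M\cong M$, the base change of $E$ along $\varphi$ is isomorphic to $E$. With $\sigma$ as in Lemma \ref{Lang}, the composite $\varphi\sigma$ is the $q'$-power map, which preserves every separable extension. So $\sigma$ extends to $E$, and Lemma \ref{Lang} gives $E=\kappa(\!(y)\!)$ with $x=f(y)\in\F_{q'}[[y]]$.

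Let $\wt f$ be the lift of $f$ with Teichm\"uller coefficients. Then $\cR_E$ is the Robba ring in $y$, with $x=\wt f(y)$. So $\wt f^*M$ is unipotent near $|y|=1$. On a closed annulus of the covering defined by $k(\!(y)\!)$, the definition of untilting gives
\[x^{1/q'^{\,l}}=\lim_{j\to\infty}\wt f\bigl(y^{1/q'^{\,j}}\bigr)^{q'^{\,j-l}}\]
uniformly. By the construction of pull-backs, for large $j$ the pull-back of $\sW$ to this annulus is isomorphic to
\[(y^{1/q'^{\,j}})^*\wt f^*(\varphi^{j-l})^*M\cong(y^{1/q'^{\,j}})^*\wt f^*M.\]
This is unipotent, because $|y^{1/q'^{\,j}}|$ tends to $1$.
\end{proof}

Now let $Z=(\bD^*)^d$ and $\wt Z=(\wt\bD^*)^d$. Let $\varphi_i$ act as $\varphi$ on the $i$th factor of $Z$ and trivially on the others, and put $\Log:=\bigotimes_i\Log(x_i)$. On a classical box, the only horizontal polynomials in the logarithms of the coordinates are the constants. By Proposition \ref{Extend},
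\begin{equation}\label{LogConst}
H^0(\wt Z,\Log)=K.
\end{equation}

\begin{thm}\label{Monodromy}
Let $\sW\in\VC(Z)$ satisfy $\varphi_i^*\sW\cong\sW$ for every $i$. Then over $\wt Z$, the $\Log$-module $\Log\otimes\sW$ has a basis of horizontal sections.
\end{thm}
\begin{proof}
Fix $\rho\in|K^\times|$ with $\rho<1$. Call a Gauss point of a product of copies of $\bD^*$ \emph{good} if all its radii have the form $\rho^{q'^{\,a}}$ with $a\in\Z$. For each $i$, consider the fibre of $\sW$ along the $i$th factor, over a geometric point above a good point of the other factors. Proposition \ref{OneVar}, applied over the field of this point, gives an extension $k(\!(y_i)\!)$ of $k(\!(x_i)\!)$. The $\varphi_j$ with $j\neq i$ generate a group that permutes these good points transitively. So the same extension works for all of them.

Pull back to the product of the $d$ resulting coverings, and call a Gauss point there good if its image is good. This product is the increasing union of the interiors of boxes whose corners are good, and each of whose sides has a good radius in its interior. Fix such a box. It contains finitely many good points. So $\sW$ has a model $M$ on it which is unipotent along each side, over each good point of the product of the other sides.

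By Lemma \ref{Generize}, over the interior of the first side we have
\[M\cong(\pr^*M_0,\ \pr^*\nabla+N\,dy_1/y_1).\]
The operator $\exp(-N\log y_1)$ then identifies $\Log(y_1)\otimes M$ with $\Log(y_1)\otimes\pr^*M_0$. Looking over a good point in the interior of the first side, we see that $M_0$ satisfies the same hypothesis as $M$, in $d-1$ variables. By induction, $\Log\otimes M$ has a horizontal basis over the interior of the box.

On each of these interiors the horizontal sections form the $K$-span of such a basis. So the restriction maps between them are bijective, and the bases glue.
\end{proof}

\subsection{A purity theorem}\label{PuritySec}
\begin{lem}\label{Transfer}
Let $\sU$ be a connection on the circle $|x|=\rho$ in $\bD$. There is $\varepsilon>0$ such that every connection on $|x|\leq\rho$ whose restriction to the circle is isomorphic to $\sU$ is trivial on $|x|<\varepsilon\rho$.
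\end{lem}
\begin{proof}
Take a model of $\sU$ at level $i$. Its Taylor series converges whenever the ratio $u$ of the coordinates of two points satisfies $|u-1|\leq\eta$, for some $\eta>0$. Choose $\varepsilon\in(0,1)$ with $|p|^b\varepsilon^{p^{-i-b}}\leq\eta$ for all $b\geq0$. For $j\geq i$, the binomial theorem gives
\[|u-1|\leq\varepsilon^{1/p^j}\quad\Longrightarrow\quad|u^{p^{j-i}}-1|\leq\eta.\]
So the pull-back of the model to level $j$ has generic radius of convergence at least $(\varepsilon\rho)^{1/p^j}$.

For large $j$, a connection as in the statement has a model on the closed disc of level $j$ which extends this pull-back. By Dwork's transfer theorem \cite[Theorem 9.6.1]{KedBook}, the model is trivial on the open disc about $0$ of radius $(\varepsilon\rho)^{1/p^j}$.
\end{proof}

The universal cover of $\bX_h$ is the disc $\bD$, with a structure of $F$-vector space for which $\pi$ acts by $x\mapsto x^{q^h}$. For a sheaf $V$ of $F$-vector spaces we write $V^*$ for the locus of sections that are non-zero at every geometric point.

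\begin{thm}\label{Purity}
Let $0\to V'\to V\to V''\to0$ be a sequence of sheaves of $F$-vector spaces which is exact on affinoid perfectoid spaces. Suppose that $V'$ and $V''$ are universal covers of Honda formal modules. Then every $\sW\in\VC(V^*)$ with $\pi^*\sW\cong\sW$ is trivial.
\end{thm}
\begin{proof}
Let $w$ be a point of $V$ that does not lie in $V'$, with values in a complete algebraically closed extension of $K$. Let $\sW_w$ be the pull-back of $\sW$ along $V'\to V^*$, $u\mapsto u+w$. We first show that $\sW_w$ is trivial. After base change we may assume that $w\in V(K)$.

Fix a circle $A\subset V'^*$, and let $\Sigma:=\{0\}\cup\{\pi^a:a\geq0\}\subset F$. The formula $(u,c)\mapsto u+cw$ defines a map $A\times\Sigma\to V^*$. By Proposition \ref{Extend}, the pull-back of $\sW$ is constant in $c$ near $c=0$. So $\sW_{\pi^aw}|_A\cong\sW|_A$ for all large $a$. By Lemma \ref{Transfer}, there is a disc $A_0$ about $0$ on which $\sW_{\pi^aw}$ is trivial for all large $a$. Since $\sW_w\cong(\pi^a)^*\sW_{\pi^aw}$, the connection $\sW_w$ is trivial on $\pi^{-a}A_0$. These discs exhaust $V'$, so $\sW_w$ is trivial.

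Now let $T\subset V''$ be a closed disc about $0$. Choose a section $T\to V$ that sends $0$ to $0$. It identifies the preimage of $T$ in $V^*$ with
\[V_T^*:=(V'^*\times T)\cup(V'\times T^*),\qquad T^*:=T\setminus\{0\}.\]
Fix $u_0\in V'^*(K)$. By Cauchy's theorem we may shrink $T$ so that $\sW$ is trivial on $\{u_0\}\times T$.

Consider a product $A_1\times T_1$ of one of two kinds: a closed annulus in $V'^*$ times $T$, or a closed disc in $V'$ times a closed annulus in $T^*$. Assume that $u_0$ is in the interior of $A_1$. The points of the Shilov boundary of $T_1$ are non-zero. By the first part of the proof, $\sW$ has a model on $A_1\times T_1$ that is trivial along $A_1$ over each of them. By Lemma \ref{Generize}, over the interior of $A_1$ the connection $\sW$ is pulled back from $T_1$. It is therefore trivial there, since it is trivial on $\{u_0\}\times T_1$.

The horizontal functions on all these products are the constants. So $\sW$ is trivial on $V'^*\times T$ and on $V'\times T^*$. The horizontal functions on their intersection $V'^*\times T^*$ are also constant, so $\sW$ is trivial on $V_T^*$. Finally, $V^*$ is the increasing union of the $\pi^{-a}V_T^*$, and $\sW$ is trivial on each of them.
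\end{proof}

\section{Applications to Drinfeld's symmetric spaces}

Until \S\ref{AnyKSec} we assume that $K\supseteq F^{\rm ab}$.

\subsection{Flags of bundles on the Fargues--Fontaine curve}\label{FlagSec}
Let $T$ be an affinoid perfectoid space over $K$. Let $X_T$ be the relative Fargues--Fontaine curve for $F$, with its Cartier divisor $i\colon T\to X_T$. Put $\cE_m:=\cO(1/m)$, a bundle of rank $m$ and degree $1$. We use the following facts from \cite[\S II.2 and Theorem III.4.5]{FS}.
\begin{enumerate}[(F1)]
\item Over a geometric point, every vector bundle is a direct sum of the stable bundles $\cO(\lambda)$.
\item A bundle that is isomorphic to $\cO^m$, or to $\cE_m$, at all geometric points is so pro-\'etale locally. Morphisms between trivial bundles are matrices over $F$, and the sheaf of automorphisms of $\cE_m$ is $D_m^\times$.
\item $H^1(X_T,\cE_h)=0$, and $T\mapsto H^0(X_T,\cE_h)$ is $D_h^\times$-equivariantly isomorphic to the universal cover of $\bX_h$.
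\item The sections of $\cE_1$ with divisor $T$ form the Lubin--Tate $F^\times$-torsor over $K$.
\end{enumerate}
In (F3), $H^0$ denotes ordinary sections. The torsor in (F4) is trivial because $K\supseteq F^{\rm ab}$. Fix a section $t$ of it, and fix isomorphisms $\det\cE_m\cong\cE_1$.

For $a>b$ let $V_{a,b}$ be the sheaf $T\mapsto\Hom(\cE_a,\cE_b)$, and put $V_m:=V_{m+1,m}$. Since $\cE_{m+1}^\vee\otimes\cE_m\cong\cE_{m(m+1)}$, fact (F3) identifies $V_m^*$ with $\bD^*$. We call its coordinate $x_m$. The element $(d_m,d_{m+1})$ acts on $V_m$ by $f\mapsto d_mfd_{m+1}^{-1}$, that is, through $j_m$.

Over a geometric point, stability implies that
\begin{equation}\label{Stable}
\text{every proper subsheaf of }\cE_m\text{ has degree at most }0.
\end{equation}
Every non-zero quotient bundle of $\cE_a$ has positive degree. Hence every section of $V_{a,b}^*$ is a surjection.

A line $z\subset\cO_T^m$ determines a modification $\cO^m\subset\cE(z)$ of degree $1$ along $T$, for which $z$ is the kernel of $\cO_T^m\to i^*\cE(z)$. Over a geometric point, (F1) gives $\cE(z)\cong\cE_j\oplus\cO^{m-j}$ for some $j$. We have $j<m$ exactly when some non-zero $F$-linear form on $\cO^m$ extends to $\cE(z)$, that is, when it vanishes on $z$.

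Let $z\in\Omega(T)$, and let $z_m$ be its projection to the last $m$ coordinates. Then $z_m$ is a line, and $\cE(z_m)$ is pro-\'etale locally isomorphic to $\cE_m$. For $a>b$, the projection $\cO^a\to\cO^b$ extends to a surjection $\cE(z_a)\to\cE(z_b)$.

\begin{defn}
Let $S$ be a type with least element $s$.
\be
\item $Y_S$ is the sheaf of tuples $(z,(\alpha_m)_{m\in S})$. Here $z\in\Omega(T)$, and $\alpha_m\colon\cE(z_m)\to\cE_m$ is an isomorphism such that $\det\alpha_m$ sends $1\in\det\cO^m$ to $t$.
\item $Z_S:=\bP^{s-1}\times\prod V_{a,b}^*$, where the product is over consecutive elements $a>b$ of $S$. The factor $\bP^{s-1}$ parametrises the invertible quotients of $i^*\cE_s$.
\item $\overline\Gamma_S$ is the group of $(g,(d_m))\in P_S\times\prod_{m\in S}D_m^\times$ with $\Nrd d_m=\det g_m$ for all $m\in S$.
\ee
\end{defn}

The group $\overline\Gamma_S$ acts on $Y_S$ by $z\mapsto gz$ and $\alpha_m\mapsto d_m\alpha_mg_m^{-1}$. It acts on $Z_S$ through the $d_m$. There is an equivariant map $Y_S\to Z_S$, which records the quotient $\cE_s/\alpha_s(\cO^s)$ and the surjections $\cE_a\to\cE_b$. For $S'\subseteq S$ there are compatible maps $Y_S\to Y_{S'}$ and $Z_S\to Z_{S'}$, the latter given by composing surjections.

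\begin{prop}\label{Torsors}
\be
\item $Y_S\to\Omega$ is a torsor under $\prod_{m\in S}D_m^1$.
\item $Y_S\to Z_S$ is a torsor under $Q_S$.
\ee
\end{prop}
\begin{proof}
(a) This follows from (F2), (F4) and the surjectivity of the reduced norms.

(b) A point of $Z_S$ gives surjections from each $\cE_m$, $m\in S$, onto one invertible sheaf on $T$. Let $\cF_m\subset\cE_m$ be their kernels. These bundles have degree $0$, and they are fibrewise semistable by (\ref{Stable}). So they are pro-\'etale locally trivial. The maps $\cF_a\to\cF_b$ are surjective. Hence the systems of trivialisations $\cO^m\cong\cF_m$ that carry these maps to the standard projections form a $P_S$-torsor.

Such a system is the same as a tuple $(z,(\alpha_m))$ above our point, with no condition on determinants. Indeed, $z$ is the kernel of $\cO_T^n\to i^*\cE_n$, and it lies in $\Omega$ because $\cE(z)\cong\cE_n$. The map $(\det g_m)_m\colon P_S\to(F^\times)^S$ is a split surjection with kernel $Q_S$. So the conditions on determinants cut out a $Q_S$-torsor.
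\end{proof}

For $S=\{n\}$, the torsor $Y_S$ is a connected component of the Drinfeld tower at infinite level; see \cite[\S7]{SW}.

Let $\wt\Omega_S\to Y_S$ and $\wt Z_S\to Z_S$ be the pull-backs of the covering $\prod_{m\in S^+}\wt\bD^*$ of $\prod_{m\in S^+}V_m^*$. If $H$ has type $S$, then $\Gamma_H$ acts on both. By Proposition \ref{Torsors}, $\wt\Omega_S\to\Omega$ is a $\Delta_S$-torsor and $\wt\Omega_S\to\wt Z_S$ is a $Q_S$-torsor. The actions of $\Delta_S$ and $Q_S$ commute. For $S=S_0$ we omit the subscript. In that case $Z=(\bD^*)^{n-1}$ and $\wt Z=(\wt\bD^*)^{n-1}$, as in \S\ref{DiscSec}.

\subsection{A sheaf of periods}\label{PeriodSec}
For an open subgroup $J$ of $\Delta_S$, the quotient $\wt\Omega_S/J$ is a finite \'etale covering of $\Omega$, and hence a rigid space \cite[Lemma 15.6]{ECD}. We call it a \emph{layer}. Let $\sA_S$ be the colimit of the push-forwards to $\Omega$ of the structure sheaves of the layers.

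Let $m\in S^+$. By (\ref{xtransform}) and Lemma \ref{Kummer}, $\sK(x_m)$ is $D_{m(m+1)}^\times$-equivariant on $V_m^*$. Note that
\[\Nrd j_m(d_m,d_{m+1})=(\Nrd d_m)^{m+1}(\Nrd d_{m+1})^{-m}.\]
So the pull-back of $\sK(x_m)$ to $Y_S$ is $\overline\Gamma_S$-equivariant, with $a=\chi_m$. It descends to a smoothly $P_S$-equivariant extension $\sL_m$ of $\cO$ by $\cO$ on $\Omega$. An element $g$ acts on the quotient through $\chi_m(g)^{-1}$.

\begin{defn}
$\Log_S:=\bigotimes_{m\in S^+}\varinjlim_a\Sym^a\sL_m$, and $\sB_S:=\sA_S\otimes\Log_S$.
\end{defn}

This is an algebra in the ind-category of $\VC(\Omega)$. Locally it is a polynomial algebra $\sA_S[\ell_m:m\in S^+]$. It carries an action of $\Gamma_H$, covering the action of $H$ on $\Omega$. It also carries commuting horizontal derivations $N_m:=\partial/\partial\ell_m$, which satisfy $\gamma N_m\gamma^{-1}=\chi_m(\gamma)N_m$. The subsheaf fixed by $\Delta_S$ and killed by the $N_m$ is $\cO$. We have $\sB_S\subseteq\sB:=\sB_{S_0}$.

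\begin{lem}\label{FiniteLayer}
For $\sV\in\VC(\Omega)$, every element of $H^0(\wt\Omega_S,\sV)$ comes from a layer.
\end{lem}
\begin{proof}
Write $\Omega$ as an increasing union of connected affinoids $X_i$. By Proposition \ref{Compare}(b), over each $X_i$ a given section $w$ comes from a layer. Let $J$ be an open subgroup fixing $w$ over $X_0$. For $\delta\in J$, the section $\delta w-w$ vanishes over $X_0$. Every connected component of a finite \'etale covering of $X_i$ meets the preimage of $X_0$. So $\delta w=w$ everywhere, and $w$ descends to $\wt\Omega_S/J$.
\end{proof}

\begin{prop}\label{Constants}
$H^0(\Omega,\sB_S)=K$.
\end{prop}
\begin{proof}
By Lemma \ref{BaseChange} we may assume that $K$ is algebraically closed, and it suffices to treat $S=S_0$. Let $\Omega'$ be a layer, and let $\sU\subset\Log_{S_0}$ be the part of degree at most $a$. The group $U$ acts on the finite-dimensional space $H^0(\Omega',\sU)$. This action is smooth, because Taylor isomorphisms fix horizontal sections.

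Since $U$ has no proper subgroup of finite index, it fixes each connected component of $\Omega'$. It acts trivially on the graded pieces of $\sU$, so it acts unipotently on $H^0(\Omega',\sU)$. A smooth unipotent action of a union of compact subgroups is trivial in characteristic zero. By Lemma \ref{SmoothEq}, every element of $H^0(\Omega',\sU)$ therefore descends to $[\Omega'/U]$. So it comes from a horizontal section of $\Log$ on $\wt Z=\wt\Omega/U$, and this is constant by (\ref{LogConst}).
\end{proof}

For $W\in\WD(\Gamma_H)$ and $\sV\in\VC^H(\Omega)$, define
\[\bV(W):=(\sB_S\otimes_KW)^{\Delta_S,\,N=0},\qquad\bW(\sV):=H^0(\Omega,\sB_S\otimes\sV).\]
Here $N=0$ refers to the operators $N_m\otimes1+1\otimes N_m$. A connection $\sV$ is \emph{$S$-admissible} if $\sB_S\otimes\sV$ has a $\sB_S$-basis of horizontal sections.

\begin{prop}\label{Formal}
The functors $\bV$ and $\bW$ are quasi-inverse rank-preserving tensor equivalences between $\WD(\Gamma_H)$ and the category of $S$-admissible objects of $\VC^H(\Omega)$.
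\end{prop}
\begin{proof}
Locally on $\Omega$, the sheaf $(\sB_S\otimes W)^{N=0}$ is the free $\sA_S$-module on $\exp(-\sum\ell_mN_m)W$. An open subgroup of $\Delta_S$ acts trivially on $W$. So Galois descent shows that $\bV(W)$ is a connection of rank $\dim W$, and that
\[\sB_S\otimes\bV(W)\stackrel{\cong}{\longrightarrow}\sB_S\otimes_KW.\]
Thus $\bV(W)$ is $S$-admissible, and $\bW\bV(W)=W$ by Proposition \ref{Constants}.

Conversely, let $\sV$ be $S$-admissible. By the same proposition, $\bW(\sV)$ is the $K$-span of a horizontal basis. So $\sB_S\otimes\bW(\sV)\cong\sB_S\otimes\sV$, and taking invariants gives $\bV\bW(\sV)=\sV$. These isomorphisms respect the group actions and tensor products.

It remains to check continuity. Each of $\bV(W)$ and $\bW(\sV)$ involves only one layer $\wt\Omega_S/J$ and a bounded degree in the $\ell_m$. An open subgroup of $\Gamma_H$ normalises $J$, and it acts continuously on this part of $\sB_S$. The map $\Gamma_H\to H$ is open. So the action on $W$ is continuous if and only if the action on $\bV(W)$ is.
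\end{proof}

\subsection{Descent to the spaces $Z_S$}
From now on $S$ is the type of $H$.

\begin{lem}\label{Smoothify}
Let $\sV\in\VC^H(\Omega)$. The underlying connection descends to an object $\sV^{\rm sm}$ of $\VC([\Omega/Q_S])$ such that $h^*\sV^{\rm sm}\cong\sV^{\rm sm}$ for all $h\in H$.
\end{lem}
\begin{proof}
Let $\fE$ be the algebra of horizontal endomorphisms of $\sV$. By Lemma \ref{BaseChange}(a), it is unchanged on restriction to a large connected affinoid $X$. The Taylor isomorphisms give a second action $\tau$ of a small open subgroup of $H$ on $\sV(X)$. This action is continuous in the operator norm and commutes with $\fE$. So the given action has the form
\begin{equation}\label{lambda}
g=\lambda(g)\tau_g
\end{equation}
for a continuous homomorphism $\lambda$ with values in $\fE^\times$. Taylor isomorphisms are natural. Hence the germ of $\lambda$ is independent of $X$, and for each $h\in H$ we have $h\lambda(g)h^{-1}=\lambda(hgh^{-1})$ for $g$ near $1$.

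Let $\Lambda\colon Q_S\to\fE^\times$ be given by Lemma \ref{Integrate}, and put $g^{\rm sm}:=\Lambda(g)^{-1}g$. For $g,g'\in Q_S$ and $h\in H$ we have
\[g^{\rm sm}g'^{\rm sm}=\Lambda(g)^{-1}\Lambda(gg'g^{-1})^{-1}gg'=(gg')^{\rm sm},\qquad hg^{\rm sm}h^{-1}=(hgh^{-1})^{\rm sm}.\]
The new action is smooth by (\ref{lambda}). Now apply Lemma \ref{SmoothEq}.
\end{proof}

For a type $S'\supseteq S$ we have $Q_{S'}\subseteq Q_S$. Let $\sW_{S'}\in\VC(Z_{S'})$ be the pull-back of $\sV^{\rm sm}$ along
\[Z_{S'}=[Y_{S'}/Q_{S'}]\longrightarrow[\Omega/Q_S].\]
The objects $\sW_{S'}$ are compatible with the maps between the spaces $Z_{S'}$. The pull-backs of $\sW_{S'}$ and of $\sV$ to $Y_{S'}$ agree. We write $\sW:=\sW_{S_0}$.

\begin{lem}\label{PartialFrob}
$\sW_{S'}$ is isomorphic to its pull-back under multiplication by $\pi$ on any one factor $V_{a,b}^*$ of $Z_{S'}$.
\end{lem}
\begin{proof}
Put $d_j:=\pi$ for $j\leq b$, and $d_j:=1$ for $j>b$. Then $(t_b,(d_j))$ lies in $\overline\Gamma_{S'}$. It acts by $\pi$ on $V_{a,b}^*$, and trivially on the other factors of $Z_{S'}$. It covers the action of $t_b\in H$ on $[\Omega/Q_S]$, so Lemma \ref{Smoothify} applies.
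\end{proof}

\subsection{Proof of Theorem A}
\begin{prop}\label{BorelCase}
Let $K$ be algebraically closed and let $\sV\in\VC^H(\Omega)$. Then $\sV$ is $S_0$-admissible, and pull-back gives an isomorphism
\[H^0(\wt Z,\Log\otimes\sW)\stackrel{\cong}{\longrightarrow}H^0(\Omega,\sB\otimes\sV)\]
which commutes with $\Delta_{S_0}$ and with $N_1,\dots,N_{n-1}$.
\end{prop}
\begin{proof}
Multiplication by $\pi$ on $V_m^*$ is $x_m\mapsto x_m^{q^{m(m+1)}}$. By Lemma \ref{PartialFrob}, Theorem \ref{Monodromy} applies to $\sW$, with $q'$ a common power of the numbers $q^{m(m+1)}$. Pull the resulting horizontal basis back to $\wt\Omega$. By Lemma \ref{FiniteLayer} it comes from a layer, so it is a horizontal basis of $\sB\otimes\sV$. By (\ref{LogConst}) and Proposition \ref{Constants}, both spaces in the statement are spanned by this basis.
\end{proof}

\begin{prop}\label{ParabolicCase}
In the situation of Proposition \ref{BorelCase}, let $m\notin S$. Then $\Delta^{(m)}$ acts trivially on $H^0(\Omega,\sB\otimes\sV)$. Moreover $N_m$ acts as zero, and so does $N_{m-1}$ if $m>1$.
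\end{prop}
\begin{proof}
Write $\wt Z=\wt Z'\times\wt Z''$, where $\wt Z'$ is the product of the factors with index in $\{m-1,m\}$. Correspondingly write $\Log=\Log'\otimes\Log''$. The group $\Delta^{(m)}$ acts trivially on $\wt Z''$ and on $\Log''$. Choose a $K$-point $z$ of $\wt Z''$. The map
\[\wt Z'\times\{z\}\longrightarrow Z_{S_m}\]
is $\Delta^{(m)}$-invariant. It lands in a slice of $Z_{S_m}$ which is a copy of $\bP^1$ if $m=1$, and of $V_{m+1,m-1}^*$ if $m>1$.

We claim that $\sW_{S_m}$ is trivial on this slice. For $m=1$ this holds because every connection on $\bP^1$ is trivial, by GAGA. For $m>1$, choose a $K$-point of $V_m^*$. Its kernel is a line bundle of degree $0$, so we obtain an exact sequence
\[0\to\cO\to\cE_{m+1}\to\cE_m\to0.\]
Applying $\Hom(-,\cE_{m-1})$ gives
\[0\to V_{m-1}\to V_{m+1,m-1}\to V''\to0,\]
where $V''$ is the sheaf of sections of $\cE_{m-1}$. By (F3), this sequence is exact on affinoid perfectoid spaces, and its outer terms are universal covers of Honda formal modules. The claim now follows from Lemma \ref{PartialFrob} and Theorem \ref{Purity}.

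Since $\sW$ is pulled back from $\sW_{S_m}$, its restriction to $\wt Z'\times\{z\}$ is $\Delta^{(m)}$-equivariantly trivial. If $r$ is its rank, then (\ref{LogConst}) gives
\[H^0(\wt Z'\times\{z\},\Log\otimes\sW)=H^0(\wt Z',\Log')\otimes z^*\Log''\otimes K^r=z^*\Log''\otimes K^r.\]
The group $\Delta^{(m)}$ acts trivially on this space, and the operators in the statement act as zero. Restriction embeds $H^0(\wt Z,\Log\otimes\sW)$ into it, because a basis remains a basis. Now use Proposition \ref{BorelCase}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
By Proposition \ref{Formal}, it is enough to show that every $\sV\in\VC^H(\Omega)$ is $S$-admissible. By Lemma \ref{BaseChange}(b) we may assume that $K$ is algebraically closed. Put $W:=H^0(\Omega,\sB\otimes\sV)$. Proposition \ref{BorelCase} gives
\[\sB\otimes_KW\cong\sB\otimes\sV.\]
By Proposition \ref{ParabolicCase} and Lemma \ref{Kernel}, the kernel of $\Delta_{S_0}\to\Delta_S$ acts trivially on $W$. By the same proposition, $N_j$ kills $W$ for every $j\notin S^+$. The subsheaf of $\sB$ fixed by that kernel and killed by those $N_j$ is $\sB_S$. Taking invariants gives $\sB_S\otimes_KW\cong\sB_S\otimes\sV$, as required.
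\end{proof}

\begin{proof}[Proof of Corollary \ref{CorB}]
(a) The connection $\bV(W)$ is unipotent on $\wt\Omega_S/J$ whenever $J$ acts trivially on $W$.

(b) If $S^+=\emptyset$, it is even trivial there. If $m\in S^+$, then $\sL_m$ is non-split by Proposition \ref{Constants}. Taking traces shows that it remains non-split on every finite \'etale covering.

(c) In the two listed cases $\wt\Omega_S=Y_{\{n\}}$. In every other case, either $S^+\neq\emptyset$ and (b) applies, or $S$ contains some $m$ with $1<m<n$. For such $m$, let $W$ be a finite-dimensional smooth representation of $D_m^\times$ that is non-trivial on $D_m^1$, with all $N_j=0$. If $\bV(W)$ were trivial on a layer of the Drinfeld tower, then $\ker(\Delta_S\to D_n^1)$ would act trivially on $\bW\bV(W)=W$. But this kernel surjects onto $D_m^1$.
\end{proof}

\subsection{Arbitrary base fields}\label{AnyKSec}
Now let $K$ be any complete extension of $F$. Put $K^\natural:=KF^{\rm ab}$ and $\cG:=\Gal(K^\natural/K)$. Let $\widehat K$ be the completion of $K^\natural$, and form $Y_S$ and $\wt\Omega_S$ over $\widehat K$.

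The bundles $\cE_m$, the isomorphisms $\cE_{m+1}^\vee\otimes\cE_m\cong\cE_{m(m+1)}$ and the coordinates $x_m$ are all defined over $\F_q$. So $\cG$ acts on each $D_m$, and on $\bS$, through its action on $k$. The group $H\times(\prod_mD_m^\times\rtimes\cG)$ acts on the sheaf of tuples $(z,(\alpha_m))$ with no condition on determinants. The compact group $\cG$ multiplies the determinants by units.

Let $\Gamma_{H,K}$ be the group of tuples $(g,(d_m),\sigma,(\gamma_m))$ with the following properties:
\begin{itemize}
\item $(g,(d_m),\sigma)$ stabilises $Y_S$, and
\item for $m\in S^+$, $\gamma_m$ is an automorphism of $\wt\bS$ lying over the automorphism of $\bS$ induced by $j_m(d_m,d_{m+1})$ and $\sigma$.
\end{itemize}
This is an extension of $\cG$ by $\Gamma_H$. The kernel $\Delta_{S,K}$ of $\Gamma_{H,K}\to H$ is a profinite extension of $\cG$ by $\Delta_S$, and $\wt\Omega_S$ is a $\Delta_{S,K}$-torsor over the $K$-analytic space $\Omega$.

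A \emph{semilinear Weil--Deligne representation} is a finite-dimensional $K^\natural$-vector space with a semilinear action of $\Gamma_{H,K}$, together with commuting $K^\natural$-linear operators $N_m$ satisfying the relations of \S\ref{MainSec}. We require that the orbit maps be continuous, and that every vector have open stabiliser in $\Delta_{S,K}$.

\begin{thm}\label{AnyK}
For every complete extension $K$ of $F$, the tensor category $\VC^H(\Omega)$ is equivalent to the category of semilinear Weil--Deligne representations of $\Gamma_{H,K}$.
\end{thm}
\begin{proof}
Lemma \ref{Kummer} holds over $K$, and $\cG$ fixes $x_m$. So the construction of $\sL_m$ gives a connection on $\Omega$ over $K$. Define $\sB_{S,K}$ as in \S\ref{PeriodSec}, using the layers $\wt\Omega_S/J$ with $J$ open in $\Delta_{S,K}$.

Such a layer is defined over the finite extension $K_J\subset K^\natural$ fixed by $J$. Its base change from $K_J$ to $\widehat K$ is $\wt\Omega_S/(J\cap\Delta_S)$, and the groups $J\cap\Delta_S$ are cofinal among the open subgroups of $\Delta_S$. So Lemma \ref{BaseChange}(b) gives
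\[H^0(\Omega,\sB_{S,K}\otimes\sV)\otimes_{K^\natural}\widehat K=H^0(\Omega_{\widehat K},\sB_S\otimes\sV)\]
for every connection $\sV$. Hence $H^0(\Omega,\sB_{S,K})=K^\natural$. By Theorem \ref{ThmA} over $\widehat K$, the module $\sB_{S,K}\otimes\sV$ has a horizontal basis for every $\sV\in\VC^H(\Omega)$.

The proof of Proposition \ref{Formal} now applies to the functors
\[\sV\mapsto H^0(\Omega,\sB_{S,K}\otimes\sV),\qquad W\mapsto(\sB_{S,K}\otimes_{K^\natural}W)^{\Delta_{S,K},\,N=0}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
Here $S=\{n\}$; write $D:=D_n$. The group $SL_n(F)$ is perfect, so every character of $\Gamma_{G^0}$ factors through $\cO_D^\times$. By Riehm's theorem \cite{Riehm}, the derived group of $\cO_D^\times$ consists of the principal units of reduced norm $1$. Hence the abelianisation of $\cO_D^\times$ is $\F_{q^n}^\times\times(1+\pi\cO_F)$, the second component being given by the reduced norm. In particular, every character of $\cO_D^\times$ is smooth on $D^1$. By Theorem \ref{ThmA},
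\[\PicCon^{G^0}(\Omega_{\widehat K})=\Hom(\F_{q^n}^\times\times(1+\pi\cO_F),\widehat K^\times).\]

The action of $\cO_D^\times$ on the Lie algebra of $\bX_n$ gives a $\cG$-equivariant character $\cO_D^\times\to k^\times$ of order $q^n-1$. Its Teichm\"uller lift defines a one-dimensional semilinear representation of $\Gamma_{G^0,K}$. Theorem \ref{AnyK} turns this into a class $[\sL]\in\PicCon^{G^0}(\Omega)$ of order $q^n-1$. Over $\widehat K$, this class generates the group of characters of $\F_{q^n}^\times$.

A character $\chi\colon1+\pi\cO_F\to K^\times$, viewed as a character of $\cO_F^\times$, gives the class of $\cO$ twisted by $\chi\circ\det$. We obtain a homomorphism
\[\Z/(q^n-1)\Z\times\Hom(1+\pi\cO_F,K^\times)\longrightarrow\PicCon^{G^0}(\Omega),\]
which is injective by base change to $\widehat K$.

Any class, after twisting by a power of $[\sL]$, becomes over $\widehat K$ the twist of $\cO$ by $\chi\circ\det$ for some $\chi\colon1+\pi\cO_F\to\widehat K^\times$. By Lemma \ref{BaseChange}(b), it has a non-zero horizontal section over $K$. This section trivialises it, and $G^0$ acts on the section through $\chi\circ\det$. So $\chi$ takes values in $K^\times$, and the homomorphism is surjective.

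The last assertion holds because $\Hom(\F_{q^n}^\times,K^\times)$ is cyclic of order $q^n-1$ when $K$ contains the unramified extension of $F$ of degree $n$.
\end{proof}

\end{document}
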